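\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pialg}{\pi_1^{\mathrm{alg}}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{The Severi Inequality for Stable Surfaces\\ and for Gorenstein Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
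\maketitle

\begin{abstract}
We prove the Severi inequality $K^2\geq 4\chi$ for stable surfaces of maximal Albanese dimension, of any Cartier index. The proof also applies to reduced Gorenstein surfaces with ample canonical sheaf and otherwise arbitrary singularities. In both cases the surface may be non-normal or reducible, and the hypothesis on the Albanese map can be replaced by one on the algebraic fundamental group. These results follow from an explicit bound for $4\chi-K^2$ in terms of Seshadri constants.
\end{abstract}

\section{Introduction}

A smooth minimal surface of maximal Albanese dimension satisfies the Severi inequality $K^2\geq 4\chi$. After partial results by Xiao \cite{Xia87}, Konno \cite{Kon96} and Manetti \cite{Man03}, this was proved by Pardini \cite{Par05}. The case of equality is described in \cite{BPS16,LZ19}, and sharp refinements have been obtained recently in \cite{DL26,DLL26}.

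Reid \cite{Rei79} conjectured that the fundamental group alone accounts for this inequality: if a minimal surface of general type has $K^2<4\chi$, then its algebraic fundamental group should be finite or commensurable with that of a curve. For the range $K^2<3\chi$ see \cite{Rei79,MP07}, and for a recent discussion see \cite{FL26}.

The moduli space of surfaces of general type is compactified by stable surfaces \cite{KSB88}, whose geography is quite different. For Gorenstein stable surfaces Noether's inequality weakens to $K^2\geq p_g-2$, by Sakai \cite{Sak80} in the normal case and Liu--Rollenske \cite{LR16} in general. The examples in \cite{LR16} show that the slope $1$ cannot be improved.

It is then natural to ask whether the Severi inequality survives on singular surfaces. If $X$ is normal with rational singularities, one can pass to the minimal resolution. In general one cannot, because the conductor and the non-rational singularities contribute to $\chi(\OO_X)$ an amount which can be comparable to $K_X^2$ (cf.\ Remark \ref{examples}). We know of no earlier treatment of the general case.

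We show that the inequality does survive, with the same constant. To treat stable surfaces and Gorenstein surfaces together, call $X$ \emph{admissible} if it is a connected reduced projective complex surface, every point of $X$ is Gorenstein or semi-log-canonical, and $K_X$ is ample. No further condition is put on the Gorenstein points.

\begin{theorem}\label{severi}
Let $X$ be an admissible surface. Assume that there is a morphism from $X$ to an abelian variety which is generically finite on every irreducible component of $X$. Then
$$K_X^2\geq 4\chi(\OO_X).$$
\end{theorem}

The inequality is sharp, also among non-normal and among reducible surfaces. It is a special case of the next theorem, which gives for singular surfaces the fibration that Reid's conjecture predicts for smooth ones. Smooth minimal surfaces of general type are included through their canonical models.

\begin{theorem}\label{group}
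Let $X$ be an admissible surface with $K_X^2<4\chi(\OO_X)$. Then $X$ has an irreducible component whose resolution $S$ satisfies one of the following conditions:

(i) $\pi_1(S)$ has finite image in $\pialg(X)$;

(ii) $S$ has a fibration with general fibre $F$ such that $\pi_1(F)$ has finite image in $\pialg(X)$.
\end{theorem}

Both results come from an inequality with no topological hypothesis.

\begin{theorem}\label{seshadri}
Let $X$ be an admissible surface with irreducible components $X_1,\dots,X_m$, and put $v_i:=(K_X|_{X_i})^2$. Assume that each $X_i$ contains a smooth point $x_i$ of $X$ at which the Seshadri constant $\varepsilon_i:=\varepsilon(K_X,x_i)$ is at least $1$. Then
$$4\chi(\OO_X)\leq K_X^2+133\sum_{i=1}^m\frac{v_i}{\sqrt{\varepsilon_i}}.$$
\end{theorem}

\vspace{2ex}
The plan of the proof is the following.

Section 2 is linear algebra. To a finite-dimensional space $V$ of functions we attach the number $z(V,V)$ of its linear Koszul cycles, divided by $2^{\dim V}$. We show that near a smooth point of a surface this number is small compared with $\dim V$, unless some element of $V$ vanishes to very high order.

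In section 3 we bound $4\chi-K^2$ in terms of $z(V,V)$, where $V$ is the space of canonical forms on a Gorenstein surface. The only tool is the self-duality of the Koszul complex, and this is why the singularities need not be analysed. Koszul complexes were used earlier to prove slope inequalities, for instance by Konno \cite{Kon99}.

In section 4 we remove the non-Gorenstein points by a partial semi-resolution and prove Theorem \ref{seshadri}.

In section 5 we apply that theorem to \'etale covers of large degree, as in \cite{Par05}, and obtain Theorems \ref{severi} and \ref{group}. We also show that an irreducible surface well below the Severi line has a pencil of small degree (Corollary \ref{pencil}).

\vspace{2ex}
\noindent\textbf{Notation and conventions.}
The ground field is $\CC$. A surface is a reduced proper scheme of pure dimension two. Admissible surfaces are Cohen--Macaulay. We write $\omega_X$ for the dualizing sheaf and $\omega_X^{[n]}$ for its reflexive powers. If $\omega_X^{[n]}$ is invertible, then $K_X$ is the class $\frac1n c_1(\omega_X^{[n]})$.

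For a nef $\QQ$-Cartier class $L$ and a smooth point $x$, the Seshadri constant $\varepsilon(L,x)$ is the infimum of $L\cdot C/\mult_xC$ over the irreducible curves $C$ through $x$. On an irreducible surface one has $\varepsilon(L,x)^2\leq L^2$.

A fibration is a morphism with connected fibres onto a smooth curve. The group $\pialg(X)$ is the profinite completion of $\pi_1(X)$. We denote by $\Lambda W$ the full exterior algebra of a vector space $W$, and we set $t_+:=\max\{t,0\}$.

\section{Koszul cycles of a space of functions}

Let $R$ be a commutative $\CC$-algebra and let $W,U\subset R$ be finite-dimensional subspaces. The Koszul differential $\partial:\Lambda W\otimes U\to\Lambda W\otimes R$ is zero on $\Lambda^0W\otimes U$, and is otherwise given by
$$\partial(w_1\wedge\dots\wedge w_j\otimes u)=\sum_{i=1}^j(-1)^{i-1}w_1\wedge\dots\wedge\widehat{w_i}\wedge\dots\wedge w_j\otimes w_iu .$$
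We define
$$z(W,U):=2^{-\dim W}\dim\ker\partial .$$
This number lies between $0$ and $\dim U$. It does not change if $W$ or $U$ is multiplied by a unit of $R$.

We shall use the following observation several times. Let a linear map between graded vector spaces, with finite-dimensional source, be the sum of a map $\partial_0$ which preserves the weights and a map which strictly lowers them. The top-weight part of an element of its kernel lies in $\ker\partial_0$. So its kernel has dimension at most $\dim\ker\partial_0$. The same holds if the second map strictly raises the weights.

\begin{lemma}\label{formal}
(i) If $W'\subset W$, then $z(W,U)\leq z(W',U)$.

(ii) If $U'\subset U$, then $z(W,U)\leq z(W,U')+\dim U/U'$.

(iii) If $R=\prod_iR_i$ is a finite product and $W_i,U_i$ are the images of $W,U$ in $R_i$, then $z(W,U)\leq\sum_iz(W_i,U_i)$.
\end{lemma}

\begin{proof}
(i) Write $W=W'\oplus W''$ and grade $\Lambda W=\Lambda W'\otimes\Lambda W''$ by the degree in $W''$. The part of $\partial$ which preserves this degree is a direct sum of $2^{\dim W''}$ copies of the differential for $(W',U)$. The other part lowers the degree.

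(ii) The subspace $\Lambda W\otimes U'$ has codimension $2^{\dim W}\dim U/U'$ in $\Lambda W\otimes U$.

(iii) Since $U\subset\bigoplus_iU_i$, we have $z(W,U)\leq\sum_iz(W,U_i)$. The kernel of $W\to W_i$ annihilates $U_i$, and so $z(W,U_i)=z(W_i,U_i)$.
\end{proof}

The next lemma is a quantitative form of Green's vanishing theorem \cite[Theorem 3.a.1]{Gre84}. The evaluation at general points is his argument.

\begin{lemma}\label{green}
Assume that $R$ is a domain, and let $k:=\dim W$ and $n:=\dim U$. Then
$$z(W,U)\leq\Big(n-\frac k2\Big)_++\sqrt{\frac n8}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{formal}(i) we may assume that $k\leq 2n$. We may also assume that $R$ is generated by $W$ and $U$, so that it is the coordinate ring of an irreducible variety. Choose general points $p_1,\dots,p_k$ on this variety. Then $W$ has a basis $w_1,\dots,w_k$ with $w_i(p_j)=\delta_{ij}$, and any set of at most $n$ of the points imposes independent conditions on $U$.

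Let $\sum_Iw_I\otimes u_I$ lie in $\ker\partial$. Here $I$ runs over the subsets of $\{1,\dots,k\}$, and $w_I$ is the corresponding wedge product. For every subset $J$ we have
$$\sum_{i\notin J}\pm w_i\,u_{J\cup\{i\}}=0.$$
Evaluating at $p_i$ gives $u_{J\cup\{i\}}(p_i)=0$. Thus $u_I$ vanishes at $p_i$ for all $i\in I$, so it lies in a fixed subspace of dimension $(n-|I|)_+$.

For a uniformly random subset $I$, the variable $|I|$ is symmetric about $k/2$ and has standard deviation $\sqrt k/2$. Therefore
$$z(W,U)\leq 2^{-k}\sum_I(n-|I|)_+\leq n-\frac k2+2^{-k}\sum_I\Big(\frac k2-|I|\Big)_+\leq n-\frac k2+\frac{\sqrt k}{4}.$$
The lemma follows since $k\leq 2n$.
\end{proof}

For $W=U$ the lemma gives only about $n/2$. When the space is graded we can do much better, by cutting it into pieces for which $k$ is almost $2n$. Cutting by a convex weight function is the usual mechanism of toric degenerations; compare \cite{Dum07}.

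\begin{pro}\label{graded}
Let $R=\bigoplus_{c\in\mathbb Z}R_c$ be a graded domain and let $V=\bigoplus_cV_c\subset R$ be a graded subspace of dimension $r>0$. Put $n_c:=\dim V_c$ and $N:=\max_cn_c$, and let $h$ be the number of $c$ with $n_c>0$. Then
$$z(V,V)\leq 3\sqrt{Nr}+\sqrt{hr/8}.$$
\end{pro}

\begin{proof}
If $N\geq r/4$, then $z(V,V)\leq r\leq2\sqrt{Nr}$. So assume that $N<r/4$, and put $\theta:=1-2\sqrt{N/r}\in(0,1)$. There are three steps.

\smallskip
(1) \emph{Choice of the cuts.} For an integer $s\geq0$, let $a_s$ and $b_s$ be the least and the greatest $c$ with $n_c\geq\theta^sN$. Then
$$\dots\leq a_1\leq a_0\leq b_0\leq b_1\leq\cdots,$$
and for large $s$ these are the extreme degrees occurring in $V$. Let $c_0<\dots<c_t$ be the distinct numbers among the $a_s$ and the $b_s$. Put $W:=\bigoplus_jV_{c_j}$, and let $U$ be the sum of the remaining $V_c$.

If $a_s<a_{s-1}$, then $n_{a_s}<\theta^{s-1}N$, and similarly for the $b_s$. Hence
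\begin{equation}\label{dimW}
\dim W\leq 2N+\frac{2N}{1-\theta}=2N+\sqrt{Nr}\leq2\sqrt{Nr}.
\end{equation}
Moreover
\begin{equation}\label{ends}
n_{c_j}+n_{c_{j+1}}\geq(1+\theta)\,n_c\qquad\text{whenever } c_j<c<c_{j+1}.
\end{equation}
This is clear if $(c_j,c_{j+1})=(a_0,b_0)$. If $(c_j,c_{j+1})$ equals $(a_s,a_{s-1})$ or $(b_{s-1},b_s)$, then $n_c<\theta^{s-1}N$, while the left-hand side is at least $\theta^sN+\theta^{s-1}N$.

\smallskip
(2) \emph{Degeneration.} Choose a convex function $\varphi$ on $[c_0,c_t]$ which is affine on each $[c_j,c_{j+1}]$, with strictly increasing slopes. In $W$ and $U$ give $V_c$ the weight $\varphi(c)$. In the target give $R_e$ the weight $2\varphi(e/2)$, for $2c_0\leq e\leq2c_t$. Extend these weights additively to exterior and tensor products.

We have $2\varphi(\frac{a+c}2)\leq\varphi(a)+\varphi(c)$, with equality exactly when $\varphi$ is affine between $a$ and $c$. So the differential $\partial$ for $(W,U)$ does not raise weights. Let $\partial_0$ be its weight-preserving part.

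For $c_j<c<c_{j+1}$, the restriction of $\partial_0$ to $\Lambda W\otimes V_c$ is the Koszul differential in which $V_{c_j}\oplus V_{c_{j+1}}$ acts by multiplication and the other summands of $W$ act by zero. It takes values in $\Lambda W\otimes(R_{c+c_j}\oplus R_{c+c_{j+1}})$. Since
$$2c_j<c+c_j<c_j+c_{j+1}<c+c_{j+1}<2c_{j+1},$$
different values of $c$ involve different graded pieces of $R$. Hence $\ker\partial_0$ is the direct sum of the kernels of these restrictions, and
\begin{equation}\label{split}
z(W,U)\leq\sum_j\ \sum_{c_j<c<c_{j+1}}z(V_{c_j}\oplus V_{c_{j+1}},V_c).
\end{equation}

\smallskip
(3) \emph{Summation.} By Lemma \ref{green} and \eqref{ends}, the term of \eqref{split} indexed by $c$ is at most $\frac{1-\theta}2n_c+\sqrt{n_c/8}$. The Cauchy--Schwarz inequality then gives
$$z(W,U)\leq\sqrt{Nr}+\sqrt{hr/8}.$$
By Lemma \ref{formal} we have $z(V,V)\leq z(W,V)\leq\dim W+z(W,U)$, and we conclude by \eqref{dimW}.
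\end{proof}

\begin{cor}\label{local}
Let $x$ be a smooth point of a surface, and let $V$ be a subspace of dimension $r>0$ of the local ring at $x$. Let $\mu$ be the greatest order of vanishing at $x$ of a nonzero element of $V$. Then
$$16\,z(V,V)\leq54\sqrt{r(\mu+1)}.$$
\end{cor}

\begin{proof}
Embed the local ring in $\CC[[u,v]]$. The initial forms of the elements of $V$ span a graded subspace $V'\subset\CC[u,v]$ of dimension $r$. Identify $V$ with $V'$ by lifting a homogeneous basis. The differential for $(V,V)$ then becomes the differential for $(V',V')$ plus terms of higher total degree. Hence $z(V,V)\leq z(V',V')$.

The degrees occurring in $V'$ lie in $[0,\mu]$, and the binary forms of degree $c$ form a space of dimension $c+1$. So Proposition \ref{graded} applies with $N,h\leq\mu+1$. Finally $16(3+1/\sqrt8)<54$.
\end{proof}

\section{The canonical Koszul complex of a Gorenstein surface}

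In this section $Y$ is a Gorenstein surface, and no positivity is required of $K_Y$. For a coherent sheaf $\cF$ we write $\cF(t):=\cF\otimes\omega_Y^{\otimes t}$ and $\cF^*:=\mathcal Hom(\cF,\OO_Y)$. We recall three standard facts on Gorenstein schemes of dimension two (see \cite[\S3.3]{BH98} for the local statements).

(a) Duals of coherent sheaves, and kernels of maps between locally free sheaves, are maximal Cohen--Macaulay. In particular they are reflexive.

(b) If $\cF$ is a subsheaf of a locally free sheaf, then $\cF\to\cF^{**}$ is injective. Both its cokernel and $\mathcal Ext^1(\cF,\OO_Y)$ have finite support.

(c) If $\cF$ is maximal Cohen--Macaulay, then Serre duality gives $h^2(\cF(1))=h^0(\cF^*)$ and $\chi(\cF^*(t))=\chi(\cF(1-t))$.

\smallskip
Put $V:=H^0(Y,\omega_Y)$. By trivializing $\omega_Y$ at the generic points, we view $V$ inside the product of the function fields of the components of $Y$. This defines $z(V,V)$.

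Let $m_0$ be the number of components of $Y$ on which all elements of $V$ vanish, and let $Y^+$ be the union of the other components. Fix $s\in V$ which vanishes on no component of $Y^+$, and let $D$ be the $1$-cycle of zeros of $s|_{Y^+}$.

\begin{pro}\label{duality}
There is a $1$-cycle $M$ on $Y$ with rational coefficients such that:

(i) $0\leq M\leq D$;

(ii) if $E\subset Y^+$ is an irreducible curve not contained in $\Sing Y$, and $s$ has the least order along $E$ among the elements of $V$, then $E$ is not a component of $M$;

(iii) $4\chi(\OO_Y)\leq K_Y\cdot M+16\,z(V,V)+4m_0$.
\end{pro}

If $V=0$, then $\chi(\OO_Y)\leq h^0(\OO_Y)\leq m_0$, and we take $M=0$. From now on let $r:=\dim V>0$. We first introduce the sheaves used in the proof.

Let $\cE:=\Lambda V\otimes\OO_Y$, a trivial bundle of rank $2^r$. Contraction with the evaluation map $V\otimes\OO_Y\to\omega_Y$ defines the Koszul differential $\partial:\cE\to\cE(1)$. Put
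$$\cZ:=\ker\big(\cE\to\cE(1)\big),\qquad\cB:=\operatorname{im}\big(\cE(-1)\to\cE\big).$$
Then $\cB\subset\cZ$ and $\cE/\cZ\cong\cB(1)$. By the definition of $z$,
\begin{equation}\label{zeta}
\zeta:=h^0(\cZ(1))=2^rz(V,V).
\end{equation}

The top-degree part of the wedge product is a perfect pairing on $\cE$. On homogeneous elements $\partial$ is self-adjoint up to sign, so $\cZ=\cB^\perp$. Define
$$\cG:=\cZ^\perp\cong(\cE/\cZ)^*,\qquad\cB':=\cB^{**}.$$
By (a), the sheaves $\cZ$, $\cG$ and $\cB'$ are maximal Cohen--Macaulay. From $\cB\subset\cZ=\cB^\perp$ we get $\cB\subset\cG\subset\cZ$. Since $\cG$ is reflexive, we obtain
\begin{equation}\label{chain}
\cB\subset\cB'\subset\cG\subset\cZ,\qquad\cG^*\cong\cB'(1).
\end{equation}
At the generic points of $Y^+$ the Koszul complex is exact, so the four sheaves coincide there and have rank $2^{r-1}$. At the other generic points we have $\cZ=\cE$ and $\cG=0$.

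The proposition follows from a lower and an upper bound for $\chi(\cZ(1))+\chi(\cG(1))$.

\begin{lemma}\label{lower}
There is a cycle $M$ with the properties (i) and (ii) of Proposition \ref{duality} such that
$$\chi(\cZ(1))+\chi(\cG(1))\geq2^r\Big(\chi(\OO_Y)-\frac14K_Y\cdot M\Big).$$
\end{lemma}

\begin{proof}
Put $p(t):=\chi(\cG(t))$. By (c) and \eqref{chain} we have $\chi(\cB'(t))=p(2-t)$. By (b) the quotient $\cB'/\cB$ has finite length, and $\chi(\omega_Y)=\chi(\OO_Y)$. So the exact sequence $0\to\cZ(1)\to\cE(1)\to\cB(2)\to0$ gives
\begin{equation}\label{first}
\chi(\cZ(1))=2^r\chi(\OO_Y)-\chi(\cB(2))\geq2^r\chi(\OO_Y)-p(0).
\end{equation}

For a local section $\alpha$ of $\cZ$ we have $\partial(s\wedge\alpha)=s\alpha$. Hence multiplication by $s$ maps $\cG(-1)$ into $\cB$. This map is injective, because the associated points of $\cG$ are the generic points of $Y^+$. Define $\cM$ by the exact sequence
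$$0\longrightarrow\cG(-1)\stackrel{s}{\longrightarrow}\cB'\longrightarrow\cM\longrightarrow0 .$$
The support of $\cM$ has dimension at most one. Let $[\cM]$ be the associated $1$-cycle, and put $M:=2^{1-r}[\cM]$.

The sheaf $\cM$ is contained in the cokernel of $s:\cG(-1)\to\cG$. The $1$-cycle of this cokernel is $2^{r-1}D$, since $\cG$ has rank $2^{r-1}$ on each component of $Y^+$. This gives (i).

Let $E$ be as in (ii). The local ring of $Y$ at the generic point of $E$ is a discrete valuation ring, and $s$ generates the image of the evaluation map there. Over this ring $V\otimes\OO_Y$ has a basis $s,e_2,\dots,e_r$ with $\partial e_i=0$. Then $\cZ=\cG$ is the exterior algebra on $e_2,\dots,e_r$, and $\cB'=\cB=s\cG(-1)$. So $\cM$ vanishes at this point, which gives (ii).

Finally $\chi(\cM(t))=p(2-t)-p(t-1)$, and therefore
$$2^{r-1}K_Y\cdot M=\chi(\cM(2))-\chi(\cM(1))=2\big(p(0)-p(1)\big).$$
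Adding $p(1)$ to both sides of \eqref{first} proves the lemma.
\end{proof}

\begin{lemma}\label{upper}
$\chi(\cZ(1))+\chi(\cG(1))\leq4\zeta+2^rm_0$.
\end{lemma}

\begin{proof}
By (c), the left-hand side is at most
$$h^0(\cZ(1))+h^0(\cG(1))+h^0(\cG^*)+h^0(\cZ^*).$$
By \eqref{chain}, both $\cG(1)$ and $\cG^*$ embed in $\cZ(1)$. So each of the first three terms is at most $\zeta$. It remains to show that the kernel of the restriction map $H^0(\cZ^*)\to H^0(\cG^*)$ has dimension at most $2^rm_0$.

Let $\lambda:\cZ\to\OO_Y$ vanish on $\cG$. Then $\lambda$ is zero at the generic points of $Y^+$. Let $Y_i$ be one of the other $m_0$ components. At its generic point $\cZ=\cE$, so $\lambda$ is given there by $2^r$ rational functions on $Y_i$.

By (b) the sheaf $\mathcal Ext^1(\cE/\cZ,\OO_Y)$ has finite support. So outside a finite set $\lambda$ extends locally to $\cE$. The $2^r$ functions are therefore regular outside a finite subset of the complete surface $Y_i$, and hence constant. Since $Y$ is reduced, these constants determine $\lambda$.
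\end{proof}

\begin{proof}[Proof of Proposition \ref{duality}]
Combine Lemmas \ref{lower} and \ref{upper} with \eqref{zeta}, and divide by $2^{r-2}$.
\end{proof}

\begin{remark}
Equality can hold in (iii). For a quintic surface in $\mathbb P^3$ one has $\chi=5$, $K_Y\cdot M=5$, $m_0=0$ and $z(V,V)=15/16$.
\end{remark}

\section{Admissible surfaces and Seshadri constants}

In this section $X$ is an admissible surface with components $X_1,\dots,X_m$. We fix $n>0$ such that $\omega_X^{[n]}$ is invertible.

\subsection{A Gorenstein model}

Let $\Sigma$ be the set of non-Gorenstein points of $X$. It is finite. It has an open neighbourhood in which all other points are smooth or double normal crossings.

By the existence of semi-resolutions (\cite[\S4]{KSB88}, \cite[Theorem 10.54]{Kol13}), applied to this neighbourhood, there is a proper birational morphism $\pi:Y\to X$ with the following properties. It is an isomorphism over $X\setminus\Sigma$. Near $\pi^{-1}(\Sigma)$ the surface $Y$ has only smooth points, double normal crossings and pinch points. No $\pi$-exceptional curve is contained in $\Sing Y$. In particular $Y$ is Gorenstein.

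Let $\nu:\bar Y\to Y$ be the normalization, which is smooth over a neighbourhood of $\Sigma$, and let $\bar C$ be its conductor. An exceptional curve $E$ with strict transform $\bar E$ satisfies $K_Y\cdot E=(K_{\bar Y}+\bar C)\cdot\bar E$. This number is negative only if $E$ is a $(-1)$-curve in the smooth locus of $Y$. After contracting such curves, we may assume that $K_Y$ is $\pi$-nef.

Write $\pi^*K_X=K_Y+\Delta$, where $\Delta$ is $\QQ$-Cartier and supported on the exceptional curves. By the negativity lemma on $\bar Y$, the coefficients of $\Delta$ are nonnegative. They are at most $1$, because the points of $\Sigma$ are semi-log-canonical.

\begin{lemma}\label{chi}
We have $\pi_*\omega_Y=\omega_X$ and $\chi(\OO_Y)=\chi(\OO_X)$.
\end{lemma}

\begin{proof}
Since $\omega_X$ satisfies Serre's condition $S_2$, we have $\pi_*\omega_Y\subset\omega_X$. Conversely, let $\sigma$ be a local section of $\omega_X$ at $x\in\Sigma$. Write $\sigma^n=u\tau$, where $\tau$ generates $\omega_X^{[n]}$ at $x$. If $u(x)\neq0$, then $\sigma$ generates $\omega_X$ on a punctured neighbourhood of $x$, hence also at $x$. This is impossible, as $x$ is not Gorenstein. So $u(x)=0$.

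Along an exceptional curve $E$ over $x$, the form $\tau$ has a pole of order at most $n$, and $u$ vanishes. Thus $n\ord_E\sigma>-n$, that is, $\ord_E\sigma\geq0$. So $\sigma$ is a regular section of $\omega_Y$.

Near $\pi^{-1}(\Sigma)$, the cokernel of $\nu_*\omega_{\bar Y}\hookrightarrow\omega_Y$ is supported on $\Sing Y$, which is finite over $X$. Hence Grauert--Riemenschneider vanishing on $\bar Y$ gives $R^1\pi_*\omega_Y=0$. It follows that $\chi(\omega_Y)=\chi(\omega_X)$, and we conclude by Serre duality on $X$ and $Y$.
\end{proof}

Choose a smooth point $x_i$ of $X$ on each $X_i$. Let $V_i$ be the space of restrictions of the elements of $V=H^0(\omega_X)=H^0(\omega_Y)$ to the generic point of $X_i$, and put $r_i:=\dim V_i$. If $r_i>0$, let $\mu_i$ be the greatest order of vanishing at $x_i$ of a nonzero element of $V_i$. As before, $m_0$ is the number of $i$ with $r_i=0$.

\begin{pro}\label{core}
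For every choice of the points $x_i$,
$$4\chi(\OO_X)\leq K_X^2+54\sum_{r_i>0}\sqrt{r_i(\mu_i+1)}+4m_0 .$$
\end{pro}

\begin{proof}
Apply Proposition \ref{duality} to $Y$ and a general $s\in V$. By (i) and (ii), the cycle $M$ is effective and contains no exceptional curve. Hence $\Delta\cdot M\geq0$. As $\pi^*K_X$ is nef and orthogonal to the exceptional curves, we get
$$K_Y\cdot M\leq\pi^*K_X\cdot M\leq\pi^*K_X\cdot D=\pi^*K_X\cdot K_Y\cdot[Y^+]=(\pi^*K_X)^2\cdot[Y^+]\leq K_X^2 .$$
By Lemma \ref{formal}(iii), $z(V,V)\leq\sum_iz(V_i,V_i)$. We bound each term by Corollary \ref{local}, using a generator of $\omega_X$ at $x_i$. Lemma \ref{chi} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{seshadri}}

\begin{lemma}\label{bounds}
If $\varepsilon_i=\varepsilon(K_X,x_i)\geq1$ and $r_i>0$, then $\mu_i\leq v_i/\varepsilon_i$ and $r_i\leq v_i+2$.
\end{lemma}

\begin{proof}
Let $Y_i$ be the component of $Y$ over $X_i$. A nonzero element of $V_i$ cuts out an effective $1$-cycle on $Y_i$, whose degree with respect to $\pi^*K_X$ is $v_i$. The multiplicity of this cycle at $x_i$ is the order of vanishing of the element. Hence $v_i\geq\varepsilon_i\mu_i$.

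For the second inequality we may assume $r_i\geq2$. Take a resolution $S\to Y_i$ on which the moving part $H$ of the linear system defined by $V_i$ is base point free. Let $L$ be the pull-back of $K_X$ to $S$. Then $L^2=v_i$ and $L\cdot H\leq v_i$, so $H^2\leq v_i$ by the Hodge index theorem.

If the system maps $S$ onto a surface in $\mathbb P^{r_i-1}$, this surface has degree at least $r_i-2$. Thus $r_i-2\leq H^2\leq v_i$.

Otherwise $H$ is numerically equivalent to $aF$, where $F$ is a fibre of a fibration and $a\geq r_i-1$. We have $L\cdot F>0$ because $K_X$ is ample. A fibre which meets the preimage of $x_i$ therefore maps onto a connected curve through $x_i$. So $L\cdot F\geq\varepsilon_i\geq1$, and $r_i-1\leq L\cdot H\leq v_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seshadri}]
We have $v_i\geq\varepsilon_i^2\geq\varepsilon_i\geq1$. If $r_i>0$, Lemma \ref{bounds} gives $r_i\leq3v_i$ and $\mu_i+1\leq2v_i/\varepsilon_i$. Hence
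$$54\sqrt{r_i(\mu_i+1)}\leq54\sqrt6\,\frac{v_i}{\sqrt{\varepsilon_i}}\leq133\frac{v_i}{\sqrt{\varepsilon_i}}.$$
If $r_i=0$, we use $4\leq133v_i/\sqrt{\varepsilon_i}$. The theorem now follows from Proposition \ref{core}.
\end{proof}

\begin{remark}
An error term is necessary. Let $X$ be a smooth double plane branched along a curve of degree $2d+6$, with $d\geq1$. Then $K_X^2=2d^2$ and $4\chi(\OO_X)-K_X^2=6d+8$, while $d\leq\varepsilon(K_X,x)\leq\sqrt2\,d$ at every point. So the factor $\varepsilon_i^{-1/2}$ cannot be replaced by anything of smaller order than $\varepsilon_i^{-1}$. We do not determine the optimal order.
\end{remark}

\section{\'Etale covers and the Severi inequality}

\subsection{Fibrations of small degree}

It is known that a small Seshadri constant at a very general point forces a fibration; see Hwang--Keum \cite{HK03}. We include a short proof of the form that we need.

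\begin{lemma}\label{fibration}
Let $S$ be a smooth irreducible projective surface and $L$ a nef $\QQ$-divisor on $S$. Let $T>0$ satisfy $2T^2<L^2$. If $\varepsilon(L,x)<T$ at a very general point $x$, then $S$ has a fibration whose general fibre $F$ satisfies $L\cdot F<T$.
\end{lemma}

\begin{proof}
Take an irreducible curve $C$ with $a:=\mult_xC\geq1$ and $L\cdot C<aT$. Since $x$ is very general, $C$ moves in a non-trivial one-parameter family of irreducible curves with a point of multiplicity at least $a$. By Ein--Lazarsfeld \cite[Corollary 1.2]{EL93}, this implies $C^2\geq a(a-1)$. On the other hand, the Hodge index theorem gives $C^2\leq(L\cdot C)^2/L^2<a^2/2$. So $a=1$ and $C^2=0$.

Distinct irreducible members of the family are therefore disjoint. Two general members of a very ample linear system on the completed parameter curve then give two disjoint, linearly equivalent, effective divisors on $S$. The Stein factorization of the pencil that they span is a fibration which contracts $C$.

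A fibration is determined by the numerical class of its fibres, so $S$ has at most countably many. Hence the fibre through the very general point $x$ is smooth, and it is equal to $C$.
\end{proof}

\begin{cor}\label{pencil}
Let $X$ be an irreducible admissible surface with $K_X^2>2$ and
$$\delta:=4\chi(\OO_X)-K_X^2>160\,(K_X^2)^{3/4}.$$
Then a resolution of $X$ has a fibration whose fibres have degree at most
$$e:=\max\big\{1,(133K_X^2/\delta)^2\big\}$$
with respect to $K_X$.
\end{cor}

\begin{proof}
By Theorem \ref{seshadri}, $\varepsilon(K_X,x)\leq e$ at every smooth point $x$. Since $K_X^2>2$ and $(133/160)^4<1/2$, we have $2e^2<K_X^2$. So Lemma \ref{fibration} applies for every $T>e$ close enough to $e$. The degrees of curves with respect to $K_X$ form a discrete set, and the claim follows.
\end{proof}

\subsection{Proofs of Theorems \ref{group} and \ref{severi}}

Let $X$ be admissible and let $\omega_X^{[n]}$ be invertible. For a finite quotient $G$ of $\pi_1(X)$, let $X_G\to X$ be the corresponding \'etale cover. The surface $X_G$ is again admissible.

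\begin{lemma}\label{covers}
Let $S$ be a resolution of a component $X_i$ of $X$, and assume that $S$ satisfies neither (i) nor (ii) of Theorem \ref{group}. Let $T\geq1$. Then there is a finite quotient $G_0$ of $\pi_1(X)$ with the following property. For every finite quotient $G$ which dominates $G_0$, each component of $X_G$ over $X_i$ contains a smooth point $x$ of $X_G$ with $\varepsilon(K_{X_G},x)\geq T$.
\end{lemma}

\begin{proof}
Let $L$ be the pull-back of $K_X$ to $S$. By the Hodge index theorem, only finitely many numerical classes $F$ satisfy $F^2=0$ and $0<L\cdot F<T$. So only finitely many fibrations of $S$ have fibres of degree less than $T$. Let $F_1,\dots,F_k$ be general fibres of these fibrations. By assumption we can choose $G_0$ such that:

(a) the image of $\pi_1(S)$ in $G_0$ has order greater than $2T^2/L^2$;

(b) the image of each $\pi_1(F_j)$ in $G_0$ has order at least $nT$.

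\noindent Both properties persist for $G$.

A component of $X_G$ over $X_i$ is resolved by a connected component $S'$ of $S\times_XX_G$. The cover $S'\to S$ is \'etale and Galois, and its group $G'$ is isomorphic to the image of $\pi_1(S)$ in $G$. By (a), the pull-back $L'$ of $L$ satisfies $L'^2>2T^2$.

Suppose that $\varepsilon(L',x)<T$ at a very general point $x\in S'$. By Lemma \ref{fibration}, there is a fibration $S'\to B'$ whose general fibre $F'$ satisfies $L'\cdot F'<T$. For $g\in G'$, the Hodge index theorem gives
$$2F'\cdot gF'=(F'+gF')^2\leq\frac{4T^2}{L'^2}<2 .$$
So $F'\cdot gF'=0$, and $G'$ preserves the fibration. We obtain a fibration $S\to B'/G'$, whose general fibre $F$ is the image of $F'$.

Since $L\cdot F\leq L'\cdot F'<T$, this is one of the $k$ fibrations above. The curve $F'$ is a connected component of the preimage of $F$. By (b) it has degree at least $nT$ over $F$. As $K_X$ is ample, we have $L\cdot F\geq1/n$. Hence $L'\cdot F'\geq T$, a contradiction.

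Thus $\varepsilon(L',x)\geq T$. Near a very general point the map $S'\to X_G$ is an isomorphism onto an open subset, and the two Seshadri constants agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Assume that no component of $X$ satisfies (i) or (ii), and fix $T\geq1$. Choose a finite quotient $G$ which dominates the groups $G_0$ given by Lemma \ref{covers} for all components of $X$. Theorem \ref{seshadri} yields
$$4\chi(\OO_{X_G})\leq\Big(1+\frac{133}{\sqrt T}\Big)K_{X_G}^2 .$$
Both $K^2$ and $\chi$ are multiplicative in finite \'etale covers; for $\chi$ on singular schemes see \cite[Example 18.3.9]{Ful98}. So the same inequality holds on $X$. Letting $T\to\infty$ gives $4\chi(\OO_X)\leq K_X^2$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{severi}]
Let $X\to A$ be the given morphism, and let $S$ be a resolution of a component of $X$. Let $Z$ be either $S$ or a general fibre of a fibration of $S$. The map $Z\to A$ is not constant, so the image of $\pi_1(Z)$ in the free abelian group $\pi_1(A)$ is infinite. Since $\pi_1(A)$ is residually finite, the image of $\pi_1(Z)$ in $\pialg(X)$ is infinite as well. Hence neither (i) nor (ii) of Theorem \ref{group} holds, and $K_X^2\geq4\chi(\OO_X)$.
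\end{proof}

\begin{remark}\label{examples}
(1) Let $\Theta$ be an ample divisor on an abelian surface $A$. Let $X\to A$ be the double cover defined by an arbitrary nonzero section of $\OO_A(\Theta)^{\otimes2}$. Then $X$ is reduced and Gorenstein, $K_X$ is the pull-back of $\Theta$, and $K_X^2=2\Theta^2=4\chi(\OO_X)$. A non-reduced branch divisor gives a non-normal surface. If the branch divisor is twice a smooth member of $|\Theta|$, then $X$ is the stable surface obtained by gluing two copies of $A$ along this curve. In this last case all of $\chi(\OO_X)$ comes from the conductor.

(2) In Theorem \ref{severi} the morphism must be defined on $X$ itself, and not only on its normalization. Let $C$ be a curve of genus two inside its Jacobian $A$, and glue $C$ to itself by the hyperelliptic involution. The result is a Gorenstein stable surface $X$ with normalization $A$. It has $K_X^2=2$ and
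$$\chi(\OO_X)=\chi(\OO_A)-\chi(\OO_C)+\chi(\OO_{\mathbb P^1})=2 .$$
\end{remark}

\end{document}
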